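# Finite-time blowup for the two-dimensional ideal MHD equations with smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the incompressible ideal MHD equations on $\mathbb R^2$ that starts from rest, is driven by forces in $C_c^\infty$ of space-time, and blows up in finite time. The energy stays bounded, while the velocity and the magnetic field both become unbounded in $L^p$ for any prescribed $p>2$. Blowup persists under fractional magnetic diffusion of small positive order, with forces of any prescribed finite smoothness.

## 1. Introduction

Consider on $\mathbb R^2$ the generalized MHD system
$$
\begin{aligned}
u_t+u\cdot\nabla u+\nabla\Pi+\nu(-\Delta)^\alpha u&=b\cdot\nabla b+\mathbf f,\\
b_t+u\cdot\nabla b+\kappa(-\Delta)^\beta b&=b\cdot\nabla u+\mathbf g,\qquad \nabla\cdot u=\nabla\cdot b=0 .
\end{aligned}\tag{1}
$$

### Known results

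Jiu and Zhao [1] proved global regularity for $\nu=0$, $\beta>3/2$. Up to logarithmic refinements (see [7]), global regularity of the unforced system is now known in the following ranges:

- $\nu=0$, $\beta>1$ (Cao–Wu–Yuan [2], Jiu–Zhao [3]);
- $\alpha>0$, $\beta\ge1$ (Fan et al. [4]);
- $\alpha\ge1$, $\alpha+\beta\ge2$ (Wu [5], Tran–Yu–Zhai [6]).

The question behind this literature is whether any dissipation is needed. When $b=0$ none is, since the planar Euler equations with a smooth force are globally regular. For ideal MHD ($\nu=\kappa=0$) the question is a long-standing open problem [2, 7].

Singularities have been constructed for one-dimensional models [8] and for free boundaries [9], and instantaneous blowup tied to non-uniqueness is obtained in [10]. To our knowledge, finite-time breakdown of the classical finite-energy solution of (1), with or without smooth forces, was not known for any value of the parameters.

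### New results

**Theorem 1.** *Let $\nu=\kappa=0$ and $c>4$. There are forces $\mathbf f,\mathbf g\in C_c^\infty(\mathbb R^2\times(0,\infty))$ with $\nabla\cdot\mathbf g=0$, and a solution $(u,b,\Pi)\in C^\infty(\mathbb R^2\times[0,1))$ of (1) with zero initial data, supported in the unit disc, such that:*

1. *The forces vanish for $t\ge1$, and $\sup_{t<1}\|(u,b)(t)\|_{L^2}<\infty$.*
2. *For $t$ near $1$ and $|x|\ge e(1-t)^c$, the solution equals a time-independent pair $(u_*,b_*)$. For some $a_0>0$,*
$$|u_*|^2+|b_*|^2=(a_0^2+o(1))\,|x|^{2-16/c}\qquad (x\to0).$$
3. *For $t$ near $1$, $\nabla u(0,t)$ has eigenvalues $\pm6(1-t)^{-4}$. If $c<8$, then*
$$\lim_{t\to1}\|u(t)\|_{L^p}=\lim_{t\to1}\|b(t)\|_{L^p}=\infty\qquad\text{for }\ \frac{2c}{8-c}\le p\le\infty .$$

Classical solutions are unique, so this is a breakdown of the solution of the Cauchy problem. Since $2c/(8-c)\to2$ as $c\downarrow4$, the energy bound cannot be improved to an $L^p$ bound for any $p>2$.

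**Theorem 2.** *Let $\nu=0$, $\kappa=1$, $c>4$ and $k\in\mathbb N$. There is $\beta_0>0$ with the following property. For $0<\beta\le\beta_0$ there are forces $\mathbf f,\mathbf g\in C^k([0,1];H^k(\mathbb R^2))$ with $\nabla\cdot\mathbf g=0$, and a smooth compactly supported solution of (1) on $[0,1)$ with zero initial data, bounded energy, and property 3 above.*

Thus on the line $\nu=0$ studied in [1–3], global regularity with $H^k$ forcing fails for small $\beta>0$.

The construction uses both forces. We do not settle the unforced problem or the endpoint $\nu=0$, $\beta=1$.

### Idea of the proof

The solution has three regions.

- In the core $|x|\le(1-t)^c$ it is a rapidly rotating linear strain, with $b=0$.
- In a surrounding annulus it carries finely layered, nearly circular velocity and magnetic fields.
- Outside the annulus it is steady and circular.

A very weak magnetic field crosses the layers and shifts their energy between kinetic and magnetic form. This changes their mean stress $\langle u\otimes u-b\otimes b\rangle$. The field required is proportional to the layer thickness, so a force that is flat at $t=1$ can supply it. We choose it so that the stress sustains the strain, while the strain carries energy from the outer layers to the inner ones. The annulus then collapses to a point.

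Designing a singular flow whose residual is smooth is the strategy of Córdoba and Martínez-Zoroa [11], developed in [12] and in OpenAI's Navier–Stokes construction (see [13]). Producing a stress by oscillations goes back to [14] and is also used in [13]. We use no theorem from these works.

## 2. The two-scale equations

Write $u=\nabla^\perp\phi$, $b=\nabla^\perp\psi$, where $\nabla^\perp=(-\partial_2,\partial_1)$, and let $\{f,g\}=\nabla^\perp f\cdot\nabla g$. We will make the residuals
$$
\mathcal F=\partial_t\Delta\phi+\{\phi,\Delta\phi\}-\{\psi,\Delta\psi\},\qquad \mathcal G=\partial_t\psi+\{\phi,\psi\}
$$
vanish to infinite order as $t\to1$.

**Coordinates.** With polar coordinates $(r,\theta)$, put
$$
\epsilon=1-t=e^{-\tau},\quad \Omega=\epsilon^{-9},\quad s=\log r,\quad y=\theta-\tfrac18\epsilon^{-8},\quad z=s+c\tau .
$$
The independent variables are $(s,\tau,y)$, so $\partial_t=\Omega(\epsilon^8\partial_\tau-\partial_y)$. We work on the strip
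$$\mathcal S=\{s\le-2c,\ 0<z\le2\},$$
on which $r\asymp\epsilon^c$ and $\tau>2$.

**The frequency.** Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Given a sequence with $s_n\le-n^2$ and $s_{n+1}\le s_n-1$, set
$$
\gamma(s)=-3-\sum_{n\ge1}\chi(s_n-s),\qquad \lambda=\exp\int_0^s\gamma,\qquad h=\frac1\lambda,\qquad \Theta=\int_0^s\lambda .
$$
For $s\le0$ we have $3\le|\gamma|\le3+|s|^{1/2}$ and $h\le r^3$. The derivatives of $\gamma$ are bounded independently of $(s_n)$. Moreover,
$$
h=O(r^N)\ \text{ for every }N,\qquad \lambda\le r^{-n-3}\ \text{ on } s_{n+1}\le s\le0. \tag{2}
$$
The sequence $(s_n)$ is chosen at the end. **All constants in Sections 3–6 are independent of it.**

**The ansatz.** Let $D=\partial_s+2$ and $L=D^2+\partial_y^2$. We take
$$
\phi=\Omega r^2(U+U_0+hp),\qquad \psi=\Omega r^2h\,(C+q). \tag{3}
$$
Here $U$ and $C$ depend on $(s,\tau,y)$, and $U_0$ depends on $(s,\tau)$. Only $v=DU_0$ enters the equations. The functions $p,q$ depend also on a $2\pi$-periodic variable $\vartheta$, in which they have mean zero. They are evaluated at
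$$\vartheta=\Theta(s)+\lambda(s)\,\eta(s,\tau,y).$$
Thus $U$ is the strain, $(p,q)$ are the layers, and $C$ is the weak field.

A prime on a function of $\vartheta$ denotes $\partial_\vartheta$. We write $\langle f\rangle$ for the $\vartheta$-average and $\operatorname{osc}f=f-\langle f\rangle$. We write $\overline f$ for the $y$-average and $f_{\ne}=f-\overline f$. Define
$$
\begin{gathered}
\partial_+=\partial_s+\gamma,\qquad \partial_-=\partial_s+2-\gamma,\qquad \partial_0=\partial_s,\qquad n_1=1+\partial_+\eta,\qquad n_2=\eta_y,\\
N_1=n_1\partial_\vartheta+h\partial_-,\qquad N_2=n_2\partial_\vartheta+h\partial_y,\qquad K=(n_1\partial_\vartheta+hD)N_1+N_2^2,\\
\mathcal D_\bullet=\epsilon^8(\partial_\tau+9)+(v+DU-1)\partial_y-U_y\partial_\bullet\qquad(\bullet\in\{+,-,0\}),\\
[f,g]_\pm=f'(n_1g_y-n_2\partial_\pm g)-g'(n_1f_y-n_2\partial_-f)+h(g_y\,\partial_-f-f_y\,\partial_\pm g).
\end{gathered}
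$$
Note that $K=(n_1^2+n_2^2)\partial_\vartheta^2+O(h)$. Put
$$
\begin{gathered}
\varpi=LU+Dv,\qquad \Xi=\langle N_1q\,N_2q-N_1p\,N_2p\rangle,\\
\Sigma=\langle (N_1p)^2-(N_2p)^2-(N_1q)^2+(N_2q)^2\rangle,
\end{gathered}
$$
and
$$
\begin{aligned}
\mathcal E&=\epsilon^8\eta_\tau+(v+DU-1)n_2-U_yn_1,\\
\mathcal R&=\mathcal D_0\varpi+(\partial_s+3)\Sigma_y+\big(D(\partial_s+4)-\partial_y^2\big)\Xi,\\
\mathcal P&=\operatorname{osc}\big(\mathcal D_+Kp+[p,Kp+h\varpi]_+-[C+q,K(C+q)]_+\big),\\
\mathcal Q&=\operatorname{osc}\big(\mathcal D_-q+[p,C+q]_-\big).
\end{aligned}
$$

**Lemma 3.** *The residuals of (3) are exactly*
$$
\begin{aligned}
\mathcal F&=\Omega^2\big(\mathcal R+\lambda\mathcal P+\lambda^2\mathcal E\,(Kp)'\big)-\Omega^2\lambda[C,KC]_+,\\
\mathcal G&=\Omega^2r^2\big(h\mathcal Q+\mathcal Eq'\big)+\Omega^2r^2h\big(\mathcal D_-C+\langle[p,q]_-\rangle\big).
\end{aligned}\tag{4}
$$
*Moreover $\overline{\mathcal R}=D\mathcal A$, where $\mathcal A=\epsilon^8(\partial_\tau+9)v-\overline{U_yLU}+(\partial_s+4)\overline\Xi$.*

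*Proof.* On two-scale functions the chain rule replaces $\partial_s$ by $\partial_s+\lambda n_1\partial_\vartheta$ and $\partial_y$ by $\partial_y+\lambda n_2\partial_\vartheta$. Hence
$$
\begin{gathered}
\nabla^\perp(r^2hf)=r(N_1f\,e_\theta-N_2f\,e_r),\qquad \Delta(r^2hf)=\lambda Kf,\\
\{r^2hf,r^2hg\}=r^2h[f,g]_-,\qquad \{r^2hf,\lambda g\}=\lambda[f,g]_+ .
\end{gathered}
$$
The operator $\partial_t+\{\Omega r^2(U+U_0),\cdot\}$ maps $\Omega\lambda f$ to $\Omega^2\lambda(\mathcal D_+f+\lambda\mathcal Ef')$. It maps $\Omega r^2hf$ to $\Omega^2r^2h(\mathcal D_-f+\lambda\mathcal Ef')$.

To compute the $\vartheta$-average of the quadratic terms in $\mathcal F$, use $\{f,\Delta f\}=\operatorname{curl}\operatorname{div}(\nabla^\perp f\otimes\nabla^\perp f)$. Averaging removes the $\vartheta$-derivatives from $\operatorname{curl}\operatorname{div}$. A symmetric tensor with $T_{\theta\theta}-T_{rr}=r^2\Sigma$ and $T_{r\theta}=r^2\Xi$ satisfies
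$$\operatorname{curl}\operatorname{div}T=(\partial_s+3)\Sigma_y+(D(\partial_s+4)-\partial_y^2)\Xi .$$
This proves (4). The last claim follows from $\overline{(DU)\varpi_y-U_y\varpi_s}=-D\,\overline{U_y\varpi}$. ∎

The last term on each line of (4) is independent of $\vartheta$ and contains a positive power of $h$; indeed $[C,KC]_+=O(h^3)$. By (2), these terms can be put into the forces. So $C$ is a free control, and it remains to solve $\mathcal E=\mathcal R=\mathcal P=\mathcal Q=0$ to infinite order.

## 3. Function classes and unknowns

In Sections 3–6, all functions are smooth on $\mathcal S$ and are trigonometric polynomials in $2y$ and $\vartheta$. Let $W=e^{-1/z}$. We use three classes.

- $\mathcal T^a$ consists of the $\vartheta$-independent functions whose derivatives of each order $j\ge0$ are bounded by $M_j\epsilon^a(\tau/z)^{M_j}$ for some $M_j$.
- $\mathcal M^a=W^2\mathcal T^a$.
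- $\mathcal O^a$ consists of the finite sums $\sum_{k\ne0}f_ke^{ik\vartheta}$ with $f_k\in W^{|k|}\mathcal T^a$.

These classes are preserved by differentiation. Multiplication by an element of $\mathcal T^{a'}$ raises the index by $a'$, and
$$\mathcal O^a\cdot\mathcal O^{a'}\subset\mathcal O^{a+a'}\oplus\mathcal M^{a+a'}.$$
Also $\gamma\in\mathcal T^0$ and $h\in\mathcal T^{12}$.

**Lemma 4.** *Let $j\ge0$. Every $f\in W^j\mathcal T^a$ has a $\tau$-primitive in $W^j\mathcal T^a$. If $j=0$, it can be taken to vanish at $z=1$.*

*Proof.* In the variables $(s,z)$ we have $\partial_\tau=c\partial_z$. Along a segment $s=\text{const}$, both $\epsilon$ and $\tau$ vary by bounded factors. For $j=0$ integrate from $z=1$. For $j>0$ integrate from $z=0$ and use $\int_0^ze^{-j/x}x^{-M}dx\lesssim W^jz^{-M}$. Derivatives are estimated in the same way. ∎

We now change unknowns so as to remove the leading response of the layers to $C$ and $U$:
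$$
\begin{aligned}
\eta&=-U+\eta_0+\hat\eta,\\
p&=p_0+CF+p^U+\hat p,& p^U&=-U\partial_+p_0+2(\partial_+U)p_0,\\
q&=q_0+CG+q^U+\hat q,& q^U&=-U\partial_-q_0 .
\end{aligned}\tag{5}
$$
The *radial* unknowns $p_0,q_0,v,\eta_0$ are independent of $y$. The *nonradial* unknowns $C,U,\hat\eta,\hat p,\hat q$ have zero $y$-average. The pair $(F,G)$ is
$$(F,G)=(1+\mathcal L+\mathcal L^2)(q_0',p_0'),$$
where
$$
\mathcal L(f,g)=\Big(vf+\partial_\vartheta^{-2}\operatorname{osc}(p_0'f''-p_0'''f-q_0'g''+q_0'''g),\ \ vg+\operatorname{osc}(p_0'g-q_0'f)\Big).
$$
Put
$$V=p_0+iq_0=\sum_{k\neq0} V_ke^{ik\vartheta},\qquad \mathcal V=\partial_\vartheta^{-2}\overline{\mathcal P}+i\overline{\mathcal Q}.$$
The unknowns $\mathbf w$ and the residuals $\mathcal N(\mathbf w)$ are assigned the following classes.

| $\mathbf w$ | $V$ | $v$ | $\eta_0$ | $C$ | $U$ | $\hat\eta$ | $\hat p,\hat q$ |
|---|---|---|---|---|---|---|---|
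| class | $\mathcal O^1$ | $\mathcal M^2$ | $\mathcal T^3$ | $\mathcal T^3$ | $\mathcal M^5$ | $\mathcal T^7$ | $\mathcal O^7$ |

| $\mathcal N$ | $\mathcal R_\ne$ | $\mathcal V$ | $\mathcal A$ | $\overline{\mathcal E}$ | $\mathcal E_\ne$ | $\mathcal P_\ne,\mathcal Q_\ne$ |
|---|---|---|---|---|---|---|
| class | $\mathcal M^5$ | $\mathcal O^9$ | $\mathcal M^{10}$ | $\mathcal T^{11}$ | $\mathcal T^7$ | $\mathcal O^7$ |

Let $X^\sigma$ be the space of unknowns with every index raised by $\sigma$, subject to the condition
$$
C=U=\eta_0=\hat\eta=\hat p=\hat q=0,\qquad (\partial_\tau+9)V=(\partial_\tau+9)v=0\qquad\text{for }z\ge1. \tag{6}
$$
Let $Y^\sigma$ be the space of residual tuples with every index raised by $\sigma$ that vanish for $z\ge1$.

Let $\mathbf w_c$ have $U=U_c:=3\epsilon^5(1-\chi(2z-1))\cos2y$ and all other entries zero. Since $L\cos2y=0$, we have $LU_c\in\mathcal M^5$. We seek $\mathbf w\in\mathbf w_c+X^0$.

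## 4. The principal part

Give each unknown the *weight* equal to its index in the table. Give $\epsilon,h,\gamma$ the weights $1,12,0$. Each residual is a finite sum of monomials built from these quantities by products, derivatives, averages and $\partial_\vartheta^{-2}$. We write $O_a$ for a sum of monomials of weight at least $a$. Define
$$
S=2C\sum_kk^3|V_k|^2,\qquad \Gamma=2\,\overline{(U_s+U)C_y}.
$$

**Proposition 5.** *We have*
$$
\begin{aligned}
\mathcal R_\ne&=-\partial_y\big(LU-(\partial_s+3)S\big)+O_6,\\
\mathcal V&=\epsilon^8(\partial_\tau+9)V+i\Gamma V'+O_{10},\\
\mathcal A&=\epsilon^8(\partial_\tau+9)v-\overline{U_yLU}+(\partial_s+4)\overline{U_yS}+O_{11},\\
\overline{\mathcal E}&=\epsilon^8\partial_\tau\eta_0+O_{12},\\
\mathcal E_\ne&=-\hat\eta_y-vU_y+O_8,\\
\mathcal P_\ne&=-\hat p''_y+P_1+O_8,\\
\mathcal Q_\ne&=-\hat q_y+P_2+O_8 .
\end{aligned}\tag{7}
$$
*Here $P_1,P_2$ have weight $7$, have zero average in $y$ and in $\vartheta$, and involve only $V,v,\eta_0,C,U$. Each of their monomials contains $C$ or $U$.*

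*Proof.* A monomial with no nonradial factor is independent of $y$. A monomial with exactly one has zero $y$-average. We use these two facts throughout.

*The phase equation.* Substitute $\eta=-U+\eta_0+\hat\eta$ into $\mathcal E$. The terms quadratic in $U$ add up to $(\gamma-2)UU_y$, which has zero average. Both formulas follow.

*The mean equation.* To lowest order, $p_\ne=Cq_0'$ and $q_\ne=Cp_0'$. Therefore
$$\Sigma_\ne=2C\langle p_0'q_0''-q_0'p_0''\rangle+O_6=S+O_6.$$
Also $\Xi=-n_1n_2\langle p'^2-q'^2\rangle+O_{14}$. This gives $\Xi=O_7$ and $\overline\Xi=\overline{U_yS}+O_{11}$. The formulas for $\mathcal R_\ne$ and $\mathcal A$ follow.

*The nonradial layer equations.* Every monomial of $\mathcal P$ and $\mathcal Q$ contains a factor from $p$ or $q$. So a nonradial monomial of weight at most $6$ is of one of two kinds.

The first kind is linear in $C$, with coefficients depending on $p_0,q_0,v$. In $(\partial_\vartheta^{-2}\mathcal P,\mathcal Q)$ these terms give
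$$C_y\big((q_0',p_0')+\mathcal L(F,G)-(F,G)\big)=C_y\,\mathcal L^3(q_0',p_0')=O_7 .$$

The second kind is bilinear in $U$ and $(p_0,q_0)$. The corresponding part of $Kp$ is $(p^U)''-2(\partial_+U)p_0''=-U\partial_+p_0''$. So these terms give
$$\partial_y(U\partial_+p_0'')-U_y\partial_+p_0''=0\ \text{ in }\mathcal P,\qquad -\partial_yq^U-U_y\partial_-q_0=0\ \text{ in }\mathcal Q.$$

At weight $7$, the hatted unknowns occur only as displayed in (7).

*The radial layer equations.* Monomials without nonradial factors contribute $\epsilon^8(\partial_\tau+9)V+O_{10}$ to $\mathcal V$. Monomials of weight at most $9$ with two factors $C$ are radial multiples of $CC_y$, so they average to zero.

It remains to compute the terms of weight $9$ that are trilinear in $C$, $U$ and $(p_0,q_0)$. Put
$$x_1=\overline{U_sC_y},\qquad x_2=\overline{UC_y}=-\overline{U_yC},\qquad x_3=\overline{U_yC_s}.$$
Only four expressions contribute. Their averaged contributions are
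$$
\begin{aligned}
\mathcal D_-q:&\quad (x_1+2x_2-x_3)p_0'+x_2\partial_-p_0',\\
[p,C]_-:&\quad -x_2\partial_+p_0'+(x_1+\gamma x_2)p_0'+(x_3-(2-\gamma)x_2)p_0',\\
\mathcal D_+Kp:&\quad (x_1+2x_2-x_3)q_0'''+x_2\partial_+q_0''',\\
-[C,Kq]_+:&\quad -x_2\partial_-q_0'''-3(x_1+\gamma x_2)q_0'''+(x_3-(2-\gamma)x_2)q_0''' .
\end{aligned}
$$
Since $\partial_--\partial_+=2-2\gamma$, the first two lines sum to $\Gamma p_0'$ and the last two sum to $-\Gamma q_0'''$. Their contribution to $\mathcal V$ is $-\Gamma q_0'+i\Gamma p_0'=i\Gamma V'$. ∎

Let $\mathcal N_0$ denote the right side of (7) without the remainders.

## 5. An explicit solution of the principal system

**Proposition 6.** *There is $\mathbf w_0\in\mathbf w_c+X^0$ with $\mathcal N_0(\mathbf w_0)=0$ and $V=Ae^{i\vartheta}$. Here $A=\epsilon\sqrt{E(z)}>0$, $A/W\in\mathcal T^1$ and $W/A\in\mathcal T^{-1}$.*

*Proof.* Define
$$
H(z)=(1-\chi(2z-1))\exp\Big(-i\int_0^ze^{-2/x}dx\Big),\qquad J=-3\operatorname{Im}(H^*H_z)=3|H|^2W^2,
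$$
where $*$ denotes complex conjugation. Put
$$
U=\epsilon^5\operatorname{Re}\big((H_z+3H)e^{2iy}\big),\qquad S=\epsilon^5\operatorname{Re}\big((H_{zz}+4H_z)e^{2iy}\big).
$$
Then $U-U_c$ and $S$ belong to $\mathcal M^5$ and vanish for $z\ge1$. On the mode $e^{2iy}$ we have $L=\partial_s(\partial_s+4)$, so $LU=(\partial_s+3)S$. Furthermore,
$$
\overline{(U_s+U)S_y}=-\epsilon^{10}\operatorname{Im}\big((H_{zz}+4H_z+3H)^*(H_{zz}+4H_z)\big)=\epsilon^{10}(J_z+4J).
$$

Take $V=Ae^{i\vartheta}$ with $A=\epsilon\sqrt{E(z)}$, and take $C=S/(2A^2)$. This agrees with the definition of $S$ in Section 4, and gives $\Gamma=\epsilon^8(J_z+4J)/E$. The second equation of the principal system is
$$\epsilon^8(\partial_\tau+9)A=\Gamma A, \tag{8}$$
which becomes $cE_z+16E=2(J_z+4J)$. It is solved by
$$
E(z)=\frac2c\Big(J(z)+\Big(4-\frac{16}c\Big)\int_0^ze^{-16(z-x)/c}J(x)\,dx\Big).
$$
Because $c>4$ and $J\ge0$, we have $E\gtrsim W^2$ on $(0,2]$. Also $E\in\mathcal M^0$. This gives the claims about $A$, and shows that $C\in\mathcal T^3$.

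Finally, solve the third equation for $v\in\mathcal M^2$ by Lemma 4, and take $\eta_0=0$. Solve the last three equations by applying $\partial_y^{-1}$ and $\partial_\vartheta^{-2}$. Condition (6) holds since $C=U=0$ for $z\ge1$. ∎

## 6. Corrections to all orders

**Proposition 7.** *For each $\sigma>0$, the linearization $d\mathcal N_0(\mathbf w_0):X^\sigma\to Y^\sigma$ has a right inverse.*

*Proof.* Dots denote increments. After applying $-\partial_y^{-1}$, the first equation reads
$$L\dot U-(\partial_s+3)\dot S=f\in\mathcal M^{5+\sigma}.$$
We have $L=(\partial_s+3)(\partial_s+1)+1+\partial_y^2$, and $1+\partial_y^2$ is invertible on even modes. So this equation has a solution that is local in $s$:
$$
\dot U=(1+\partial_y^2)^{-1}f,\qquad \dot S=(\partial_s+1)\dot U .
$$
Both functions lie in $\mathcal M^{5+\sigma}$ and vanish for $z\ge1$.

Write $\dot V_1=A\zeta$, with $\zeta$ to be determined. By the definition of $S$, we have $\dot S=2A^2\dot C+4A^2C\operatorname{Re}\zeta$. We obtain the required $\dot S$ by choosing
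$$\dot C=\frac{\dot S}{2A^2}-2C\operatorname{Re}\zeta .$$
Then $\dot\Gamma=\Gamma_1-2\Gamma\operatorname{Re}\zeta$, where
$$\Gamma_1=2\,\overline{(\dot U_s+\dot U)C_y}+A^{-2}\,\overline{(U_s+U)\dot S_y}\in\mathcal T^{8+\sigma}$$
is already known.

Let $\sum g_ke^{ik\vartheta}\in\mathcal O^{9+\sigma}$ be the datum in the second equation. That equation is
$$\epsilon^8(\partial_\tau+9)\dot V_k-k\Gamma\dot V_k-\delta_{k1}\dot\Gamma A=g_k .$$
Put $B=\Omega A$. By (8), $\epsilon^8B_\tau=\Gamma B$.

For $k\ne1$ the equation becomes
$$\epsilon^8\partial_\tau(\Omega B^{-k}\dot V_k)=\Omega B^{-k}g_k .$$
The right side carries the weight $W^{|k|-k}$. Lemma 4 therefore gives $\dot V_k\in W^{|k|}\mathcal T^{1+\sigma}$.

For $k=1$ the equation becomes
$$
\epsilon^8\partial_\tau(B^2\operatorname{Re}\zeta)=B^2\Big(\Gamma_1+\frac{\operatorname{Re}g_1}A\Big),\qquad \epsilon^8\partial_\tau\operatorname{Im}\zeta=\frac{\operatorname{Im}g_1}A .
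$$
Lemma 4, with $j=2$ and $j=0$ respectively, gives $\zeta\in\mathcal T^\sigma$. Hence $\dot V\in\mathcal O^{1+\sigma}$ and $\dot C\in\mathcal T^{3+\sigma}$.

The remaining equations are triangular. Solve for $\dot v$ and $\dot\eta_0$ by Lemma 4, with $\dot\eta_0=0$ at $z=1$. Then solve for the hatted increments by applying $\partial_y^{-1}$ and $\partial_\vartheta^{-2}$. All sources vanish for $z\ge1$, and so do $C$, $U$ and $\Gamma$. Hence (6) holds. ∎

**Corollary 8.** *There are $\mathbf w_n\in X^{n/2}$, $n\ge1$, such that $\mathcal N(\mathbf w_0+\dots+\mathbf w_n)\in Y^{(n+1)/2}$ for all $n\ge0$.*

*Proof.* Under (6), all residuals vanish for $z\ge1$. Every term of $\mathcal R$ and $\mathcal A$ contains $LU$, $v$, or the $\vartheta$-average of a product of oscillatory functions, so it carries the factor $W^2$.

Each component of $\mathcal N_0$ is homogeneous in weight. The monomials of $\mathcal N-\mathcal N_0$ exceed that weight by at least $1/2$. The product rules of Section 3 therefore give $\mathcal N(\mathbf w_0)\in Y^{1/2}$. They also give
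$$
\mathcal N(\mathbf w+\dot{\mathbf w})-\mathcal N(\mathbf w)-d\mathcal N_0(\mathbf w_0)\dot{\mathbf w}\in Y^{\sigma+1/2}
$$
whenever $\mathbf w\in\mathbf w_0+X^{1/2}$, $\dot{\mathbf w}\in X^\sigma$ and $\sigma\ge1/2$. Now use Proposition 7 to solve successively
$$d\mathcal N_0(\mathbf w_0)\mathbf w_n=-\mathcal N(\mathbf w_0+\dots+\mathbf w_{n-1}).\qquad∎$$

## 7. Proof of Theorem 1

**Step 1: summation.** Let $\mathcal S'=\mathcal S\cap\{z\ge\tau^{-2}\}$. On $\mathcal S'$, every factor $(\tau/z)^M$ is $O(\epsilon^{-\delta})$ for each $\delta>0$.

We can therefore choose $\rho_n\to-\infty$ with the following property. In each component of weight $a$, the derivatives of $\chi(\rho_n-s)\mathbf w_n$ of order at most $n$ are bounded on $\mathcal S'$ by $2^{-n}\epsilon^{a+n/4}$. The $\rho_n$ do not depend on $(s_n)$. Set
$$\mathbf w=\mathbf w_0+\sum_{n\ge1}\chi(\rho_n-s)\mathbf w_n .$$
The sum is locally finite. It satisfies (6), because the cutoffs depend only on $s$.

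Call a function *negligible* if each of its $(s,\tau,y,\vartheta)$-derivatives is $O(r^N)$ for every $N$, uniformly in $(s_n)$. The sum $\mathbf w$ differs from $\mathbf w_0+\dots+\mathbf w_n$ by $O(\epsilon^{n/4})$, with all derivatives. By Corollary 8, $\mathcal E,\mathcal R,\mathcal P,\mathcal Q$ are negligible on $\mathcal S'$.

In the zone $\mathcal Z=\{\tau^{-2}\le z\le2\tau^{-2}\}$ we have $W\le e^{-\tau^2/2}$. The same comparison shows that $p$, $q$, $v$ and $U-U_c$ are negligible on $\mathcal Z$.

**Step 2: extension to the plane.** Multiply $p,q,C,v$ and $U-U_c$ by $\chi(\tau^2z-1)$. Define $U_0$ by $DU_0=v$, with $U_0=0$ for $z\le\tau^{-2}$. For $z\le\tau^{-2}$, formula (3) now reads
$$\phi=\phi_c:=3\epsilon^{-4}r^2\cos2y,\qquad\psi=0 .$$
We use this formula down to the origin. Since $\phi_c$ is a harmonic quadratic polynomial in $x$, the residuals vanish there.

For $1\le z\le2$, condition (6) says that $u$ and $b$ are circular fields independent of $t$. Extend $u$ and $\psi$ to $z\ge2$ independently of $t$. Steady circular fields have $\mathcal F=\mathcal G=0$.

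Choose $t_0\in(0,1)$ so that $t\ge t_0$ and $z\le2$ imply $s\le-2c-1$. Multiply $u$ and $\psi$ by $\chi(-2c-s)$. For $t\ge t_0$ this only changes steady circular fields into other steady circular fields.

We now have smooth divergence-free fields on $\mathbb R^2\times[t_0,1)$, supported in a fixed compact subset of the unit disc. Their residuals are supported in $\{\tau^{-2}\le z\le1\}$.

**Step 3: choice of the frequency.** The residuals consist of terms of two types. For $z\ge2\tau^{-2}$ this follows from (4). On $\mathcal Z$ it follows by expanding around $(\phi_c,0)$.

Terms of the first type are independent of $\vartheta$ and contain a factor $h$. Their $(x,t)$-derivatives of order $j$ are $O(h\,r^{-M_j})$. By (2) these tend to zero as $t\to1$, for any choice of $(s_n)$.

Terms of the second type contain a negligible factor. Each $(x,t)$-derivative costs at most $\lambda$ times a fixed power of $1/r$. So their derivatives of order $j$ are bounded by
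$$M_{N,j}\,\lambda^{j+2}r^N\qquad\text{for every }N,$$
where $M_{N,j}$ **does not depend on** $(s_n)$.

Put $N(n)=(n+2)(n+3)+n+1$. Choose the $s_n$ successively, so negative that $M_{N(n),j}\,e^{s_n}\le1$ for all $j\le n$. By (2), on $s_{n+1}\le s\le s_n$ all derivatives of order at most $n$ of these terms are bounded by $r^n$.

Hence every derivative of $\mathcal F$ and $\mathcal G$ tends to zero uniformly as $t\to1$. Extended by zero to $t\ge1$, both are smooth.

**Step 4: the forces.** Multiply $u$ and $\psi$ by a smooth function of $t$ that vanishes for $t\le t_0$ and equals $1$ near $t=1$. The data are now zero, and $\mathcal F,\mathcal G\in C_c^\infty(\mathbb R^2\times(0,\infty))$. Put $\mathbf g=\nabla^\perp\mathcal G$.

The function $\mathcal F$ is the curl of the compactly supported field $u_t+u\cdot\nabla u-b\cdot\nabla b$, so it has zero integral. We use Bogovskii's operator $\mathfrak B$ on the unit disc [15, §III.3]. It is a linear right inverse of the divergence on mean-zero functions, preserves $C_c^\infty$, and is bounded from $H_0^j$ to $H_0^{j+1}$ for all $j$.

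Put $\mathbf f=(\mathfrak B\mathcal F)^\perp$. Then $\mathbf f$ is smooth and compactly supported, vanishes for $t\ge1$, and has curl $\mathcal F$. The field $\mathbf f-u_t-u\cdot\nabla u+b\cdot\nabla b$ is curl-free and supported in the disc. It therefore equals $\nabla\Pi$ for a smooth $\Pi$ supported in the disc.

This proves (1). The energy inequality $\|(u,b)(t)\|_{L^2}\le\int_0^1\|(\mathbf f,\mathbf g)\|_{L^2}\,dt$ gives property 1.

**Step 5: the singularity.** The claim about $\nabla u(0,t)$ follows from the formula for $\phi_c$.

For $1\le z\le2$ we have $u=\Omega r(N_1p_0+v)e_\theta$ and $b=\Omega r(N_1q_0)e_\theta$. There $\Omega A=a_0r^{-8/c}$, with $a_0=e^{8/c}\sqrt{E(1)}>0$. Hence the steady exterior fields satisfy
$$
u_*=a_0r^{1-8/c}(-\sin\Theta+o(1))\,e_\theta,\qquad b_*=a_0r^{1-8/c}(\cos\Theta+o(1))\,e_\theta \tag{9}
$$
as $r\to0$. This is property 2.

The derivative $\Theta_s=\lambda$ is monotone and tends to infinity as $s\to-\infty$. So the averages of $\sin^2\Theta$ and $\cos^2\Theta$ over unit $s$-intervals tend to $1/2$. If $c<8$, it follows that neither $u_*$ nor $b_*$ belongs to $L^p$ when $p(8/c-1)\ge2$. Fatou's lemma gives property 3. ∎

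## 8. Proof of Theorem 2

Take $\lambda=r^{-d}$, so that $\gamma=-d$, with a constant $d\ge3$. The exponents $M_j$ for the terms of the first type in Step 3 do not depend on $d$. Fix $d=d(k,c)$ so large that those terms, and also the cut-off function $\Omega r^2hC$, tend to zero in $H^{k+3}$ together with $k$ time derivatives. Then $(-\Delta)^\beta(\Omega r^2hC)$ can be put into the force.

Set $\beta_0=1/(4c(d+1))$. For $0<\beta\le\beta_0$,
$$m:=(\lambda/r)^{2\beta}\le r^{-1/(2c)},\qquad\text{so that } m\in\mathcal T^{-1/2}.$$

**Diffusion of the layers.** We use the classical expansion of a multiplier on an oscillatory function [16, Ch. VIII, §7]. Let $a\in C_c^\infty$, let $\Phi$ be real with $\nabla\Phi\ne0$ on $\operatorname{supp}a$, and let $P(\xi)=|\xi|^{2\beta}$. Then, as $\mu\to\infty$,
$$
(-\Delta)^\beta(ae^{i\mu\Phi})(x)\sim e^{i\mu\Phi(x)}\sum_{\iota}\frac{(\partial^\iota P)(\mu\nabla\Phi(x))}{\iota!}\,(-i\partial_{x'})^\iota\big(a(x')e^{i\mu R(x,x')}\big)\Big|_{x'=x},
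$$
where $R=\Phi(x')-\Phi(x)-\nabla\Phi(x)\cdot(x'-x)$.

The term with multi-index $\iota$ is $O(\mu^{2\beta-|\iota|/2})$. With enough terms, the remainder is smaller than any prescribed power of $1/\mu$ in any prescribed Sobolev norm, including derivatives in parameters. The singularity of $P$ at $\xi=0$, and the region away from $\operatorname{supp}a$, contribute $O(\mu^{-\infty})$ by nonstationary phase.

Apply this to each harmonic of the cut-off function $q$, after a time-independent dyadic partition in $r$. Rescale each annulus to unit size, so that $\mu\asymp r^{-d}$. Extend $\eta$ by multiplying it by $\chi(2\tau^2z-1)$, which equals $1$ on $\operatorname{supp}q$. Since $\eta=O(\epsilon^2)$ with all derivatives, we may also Taylor expand the coefficients in $\eta$. For every $N$ we obtain
$$(-\Delta)^\beta(r^2hq)=r^2hm\,\mathcal B_Nq+\text{remainder}.$$
Here $\mathcal B_N$ is a finite sum of differential operators in $(s,y)$ composed with Fourier multipliers in $\vartheta$. Its coefficients are polynomials in $h$, $\eta$ and the derivatives of $\eta$. The annulus $r\asymp2^{-j}$ contributes $O(2^{-jN})$ to the remainder in $C^k_tH^{k+1}_x$. The same holds with $\Omega q$ in place of $q$.

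**The modified hierarchy.** Add $\epsilon^9m\mathcal B_Nq$ to $\mathcal Q$. This term has weight at least $9+\frac12$, so $\mathcal N_0$ is unchanged.

Delete the requirement $(\partial_\tau+9)V=0$ from (6), and allow the component $\mathcal V$ of $Y^\sigma$ to be nonzero for $z\ge1$. The other residuals still vanish there, because all fields are circular. The proofs of Proposition 7 and Corollary 8 apply unchanged, since they only use a gain of $1/2$.

Stop after finitely many steps, so that all residuals are $O(r^{N+10})$ on $\mathcal S'$ with all derivatives. Apply the inner cutoff of Step 2.

**The exterior.** On $1\le z\le2$ we have $\eta=0$. The radial profiles $\mathsf p=\Omega p$ and $\mathsf q=\Omega q$ satisfy
$$\partial_t\mathsf p=O(r^N),\qquad \partial_t\mathsf q+m\mathcal B_N\mathsf q=O(r^N).$$
For the first relation, invert the time-independent operator $K=\partial_\vartheta^2+O(h)$ by a finite Neumann series.

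Use the variables $s$ and $\mathsf t=(1-t)r^{-1/c}$. The region $z\ge1$, $t\le1$ becomes $0\le\mathsf t\le e^{-1/c}$. The second relation, without its error term, becomes
$$\partial_{\mathsf t}\mathsf q=r^{1/c}m\,\mathcal B_N\mathsf q .$$
The operator on the right gains a factor $r^{1/(2c)}$ on functions with bounds on all derivatives.

Hence a sufficiently high Picard iterate $\mathsf q^\sharp$, started from $\mathsf q|_{z=1}$, solves this equation up to $O(r^N)$ on the whole region. It is a polynomial in $\mathsf t$. Iterating the integral equation for $\mathsf q-\mathsf q^\sharp$ shows that this difference is $O(r^N)$ on $1\le z\le2$, with all derivatives. The same is true of $\mathsf p-\mathsf p^\sharp$, where $\mathsf p^\sharp=\mathsf p|_{z=1}$.

Pass from $(\mathsf p,\mathsf q)$ to $(\mathsf p^\sharp,\mathsf q^\sharp)$ with the cutoff $\chi(z-1)$, and extend $\Omega v$ independently of $t$. Apply the outer cutoff and the time cutoff as before.

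**Conclusion.** Away from $(x,t)=(0,1)$, the fields are smooth up to $t=1$. Near that point, the remaining local residuals and their derivatives of order at most $2k+3$ are $O(r^{N-M})$, where $M$ depends only on $k,c,d$. The dyadic remainders are summable in $C^k_tH^{k+1}_x$.

For $N$ large we conclude that $\mathcal F$ and $\mathcal G+(-\Delta)^\beta\psi$ belong to $C^k([0,1];H^{k+1})$. Step 4 then supplies the forces, the pressure and the energy bound.

Finally, $\mathsf q^\sharp-\mathsf q|_{z=1}=o(r^{-8/c})$ with all derivatives. So (9) holds for the pointwise limits of $u$ and $b$ at $t=1$, and Step 5 gives property 3. ∎
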